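\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newcommand{\Proof}{\noindent{\bf Proof.}\quad}
\newcommand{\Proofof}[1]{\medskip\noindent{\bf Proof of #1.}\quad}
\newcommand{\Cc}{{\mathbb C}}
\newcommand{\ot}{\otimes}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{The quantum chromatic number of Kneser graphs, Johnson graphs
and other graphs of small projective rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the quantum chromatic number of any graph is at most a constant
times the square of its projective rank, and hence of its fractional chromatic
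number. In particular, the Kneser graph $K(n,d)$, of chromatic number $n-2d+2$,
has a quantum coloring with $O((n/d)^2)$ colors. It follows unconditionally that
no function of the quantum chromatic number bounds the chromatic number.
We also show that eleven quantum colors already allow arbitrarily large chromatic
number, and that for Hamming and Johnson graphs the smallest eigenvalue alone
does not control the quantum chromatic number.
\end{abstract}

\section{Introduction}

The quantum chromatic number of a graph lies between an eigenvalue bound and the
ordinary chromatic number. We ask where it lies when these two are far apart.

A regular graph $\Gamma$ of valency $k>0$ and smallest eigenvalue $\theta$ needs
at least $h(\Gamma)=1-k/\theta$ colors. This bound of Hoffman is one of the
applications for which Brouwer, Cioab\u{a}, Ihringer \& McGinnis \cite{BCIM}
determined $\theta$ for the distance-$j$ graphs $H(d,q,j)$ and $J(n,d,j)$ of the
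Hamming and Johnson schemes when $j$ is large. The bound can be very weak.
The Kneser graph $K(n,d)=J(n,d,d)$ has $h=n/d$, but Lov\'asz \cite{Lo} showed by
topological means that $\chi=n-2d+2$.

All spaces below are finite-dimensional complex Hilbert spaces, and all
projections are orthogonal. A {\em quantum $c$-coloring} of $\Gamma$ gives each
vertex $x$ projections $P_x^1,\dots,P_x^c$ on a common nonzero space, such that
$$
\sum_i P_x^i=I, \qquad\mbox{and}\qquad P_x^iP_y^i=0 \mbox{ whenever } x\sim y .
$$
The least possible $c$ is the {\em quantum chromatic number} $\chi_Q(\Gamma)$.
It is the least number of colors with which two players who share entanglement
can always win the coloring game on $\Gamma$ (Cameron et al.\ \cite{CMNSW}).
One has $h\le\chi_Q\le\chi$ (see \cite{EW}), and the smallest eigenvalues of
Hamming and Johnson graphs are now used to bound or determine their quantum
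chromatic numbers \cite{LCLL,NKZ}.

A basic problem is how much smaller than $\chi$ the number $\chi_Q$ can be.
The graph $H(4t,2,2t)$ has $\chi_Q\le 4t$ \cite{AHKS,BCW}, while its chromatic
number is exponential in $t$ \cite{FR}. To our knowledge no larger gap has been
proved unconditionally. Ciardo \cite{Ci} obtained graphs with $\chi_Q=3$ and
arbitrarily large $\chi$ from a conjectural quantum version of Khot's $d$-to-$1$
conjecture. We show that the gap is unbounded, and that this happens already for
Kneser graphs. The precise statements follow.

\subsection{General graphs}

The {\em projective rank} $\xi_f(\Gamma)$ of Man\v{c}inska \& Roberson \cite{MR}
is the infimum of $N/r$ over all families $(\Pi_x)$ of projections of rank
$r\ge1$ on $\Cc^N$ with $\Pi_x\Pi_y=0$ for $x\sim y$. Diagonal projections give
the fractional chromatic number $\chi_f$, and $r=1$ gives the orthogonal rank
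$\xi$. So $\xi_f\le\min(\chi_f,\xi)$. Taking $\Pi_x=\bigoplus_iP_x^i$ shows that
$\xi_f\le\chi_Q$. Our main result is a converse.

\begin{Theorem}\label{main}
There is an absolute constant $C$ such that every finite graph $\Gamma$ satisfies
$$\xi_f(\Gamma)\le\chi_Q(\Gamma)\le C\,\xi_f(\Gamma)^2 .$$
In particular, $\chi_Q\le C\chi_f^2$ and $\chi_Q\le C\xi^2$.
\end{Theorem}

The number $v$ of vertices plays no role here, whereas rounding a fractional
coloring to an ordinary one can cost a factor of order $\log v$.
The proof gives $C=4\cdot10^6$. We do not know whether the exponent 2 is needed.

\subsection{Kneser graphs}

Theorem \ref{main} turns each Erd\H{o}s-Ko-Rado theorem that meets the ratio
bound into an upper bound for $\chi_Q$ in terms of the smallest eigenvalue.

\begin{Corollary}\label{kneser}
Let $\Gamma$ be vertex-transitive on $v$ vertices, with a coclique of size
$v/h(\Gamma)$. Then $h(\Gamma)\le\chi_Q(\Gamma)\le C\,h(\Gamma)^2$.
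In particular, for $n\ge2d$,
$$n/d\le\chi_Q(K(n,d))\le C\,(n/d)^2 .$$
\end{Corollary}

Thus $K(3d,d)$ has $\chi=d+2$ and bounded $\chi_Q$. Haviv \cite{Hav} showed that
$\xi(K(n,d))\ge\frac12(n-2d+2)$, so the orthogonal rank is not bounded by a
function of $\chi_Q$ either. A small part of Lov\'asz' theorem does survive.

\begin{Proposition}\label{four}
If $n\ge2d+2$, then $\chi_Q(K(n,d))\ge4$.
\end{Proposition}

\subsection{Borsuk graphs}

The Borsuk graph $B(k,\eps)$ has as vertices the points of the unit sphere $S^k$,
with $x\sim y$ when $|x+y|<\eps$. By the theorems of Borsuk-Ulam and
De Bruijn-Erd\H{o}s it has a finite subgraph with $\chi\ge k+2$.
For these graphs we get a small constant.

\begin{Theorem}\label{eleven}
For each $k\ge1$ there is an $\eps>0$ such that $B(k,\eps)$ has a quantum
$11$-coloring. Hence there are finite graphs with $\chi_Q\le11$ and arbitrarily
large chromatic number.
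\end{Theorem}

We do not reach the value 3 of the conditional result in \cite{Ci}.

\subsection{Johnson and Hamming graphs}

For $J(n,d,j)$ the behavior depends on the size $s=d-j$ of the intersection of
two adjacent sets.

\begin{Theorem}\label{johnson}
Let $n\ge2d$ and $0<j<d$, and put $s=d-j$.

(i) $\chi_Q(J(n,d,j))\le C\binom{n}{s+1}^2\big/\binom{d}{s+1}^2$.

(ii) $\xi_f(J(n,d,j))\ge\frac14 s^{2^{-\ell}}$, where
$\ell=\lceil\log_{4/3}(d/s)\rceil$.
\end{Theorem}

So $\chi_Q$ is bounded when $s$ and $n/d$ are bounded. When $s$ grows linearly
it is not.

\begin{Corollary}\label{hamming}
Fix $q\ge2$ and $0<\delta<1$, and let $d\to\infty$ with $j/d\to\delta$.
Then $\chi_Q(J(2d,d,j))\ge d^{\Omega(1)}$, and
$\chi_Q(H(d,q,j))\ge d^{\Omega(1)}$ if $j$ is even.
\end{Corollary}

For $\delta>\frac12$ and $\delta>1-\frac1q$, respectively, the main theorems of
\cite{BCIM} show that these graphs have $h=2j/(2j-d)$ and $h=qj/(qj-(q-1)d)$.
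Both values stay bounded. Hence $\xi_f$ cannot be replaced by any function of $h$
in Theorem \ref{main}.

\section{The general case}

A {\em color} on a space $H$ is a family $Z=(Z_x)$ of projections on $H$ with
$Z_xZ_y=0$ for $x\sim y$. Direct sums of colors are colors, and so is
$(Z_x\ot I)$. An operator $X$ {\em lives on} $Z_x$ if $X=Z_xXZ_x$.
A {\em weak $c$-coloring} consists of colors $Z^1,\dots,Z^c$ and positive
semidefinite operators $E_x^i$ living on $Z_x^i$, with $\sum_iE_x^i=I$ for all $x$.

We first solve $\sum_iE_x^i=I$ without positivity, but with norms that do not
depend on the dimension. Next we make the solution positive, and finally we turn
it into projections. The random conjugates of Lemma \ref{frame} and the
`first success' projections of Proposition \ref{dilate} are familiar from remote
state preparation \cite{BHLSW}. The plan of treating most of the space directly
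and then absorbing a small remainder resembles the dimension reduction of
Tikuisis \& Winter \cite{TW} for $C^*$-algebras.

We may assume that $\Gamma$ has an edge. In this section $\Pi=(\Pi_x)$ is a color
on $\Cc^N$ in which all projections have rank $\alpha N$, so that
$0<\alpha\le\frac12$. Replacing $\Pi_x$ by $\Pi_x\ot I$ we make $N$ as large as
needed. Put $m=\lceil500/\alpha\rceil$. We write $\|\cdot\|$, $\|\cdot\|_1$ and
$\|\cdot\|_2$ for the operator, trace and Hilbert-Schmidt norms.
A {\em reflection} is a Hermitian matrix with square $I$.

\subsection{Auxiliary results}

\begin{Lemma}\label{frame}
For large $N$ there are colors $Z^1,\dots,Z^m$ on $\Cc^N$ and a number
$0<\lambda\le1$ such that $S_x=\lambda\sum_aZ_x^a$ satisfies
$\frac12I\le S_x\le I$ for all $x$.
\end{Lemma}
\Proof
Let $Z_x^a=U_a\Pi_xU_a^*$ for independent Haar unitaries $U_a$, and put
$A_x=(m\alpha)^{-1}\sum_aZ_x^a-I$. Fix $x$ and a unit vector $u$.
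Then $\langle u,Z_x^au\rangle$ is distributed as $\beta=|\Pi_xg|^2/|g|^2$,
where $g$ is a standard complex Gaussian vector. Since $\beta$ is independent of
$|g|^2$, which has mean $N$, Jensen's inequality gives
${\mathbb E}\,e^{tN\beta}\le{\mathbb E}\,e^{t|\Pi_xg|^2}=(1-t)^{-\alpha N}$
for $t<1$. The Chernoff bound now yields
$$\Pr\left(|\langle u,A_xu\rangle|>\tfrac16\right)
\le2e^{-m\alpha N/108}\le2e^{-4.6N}.$$
The unit sphere has a $\frac14$-net of size at most $9^{2N}<e^{4.4N}$, and
$\|A_x\|$ is at most twice the maximum of $|\langle u,A_xu\rangle|$ on this net.
So for large $N$ some choice of the $U_a$ has $\|A_x\|\le\frac13$ for all $x$.
Take $\lambda=3/(4m\alpha)$.
\qed

\medskip
We use three known facts. Hastings \cite{Has} proved that for independent Haar
unitaries $U_1,U_2$, the largest eigenvalue of the map
$B\mapsto\frac14\sum_j(U_jBU_j^*+U_j^*BU_j)$ on traceless matrices tends in
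probability to $\frac12\sqrt3<\frac78$. So for large $N$ we can fix $U_1,U_2$
such that all matrices $B$ satisfy
\begin{equation}\label{gap}
\sum_{j=1}^2\|B-U_j^*BU_j\|_2^2\ge\tfrac12\left(\|B\|_2^2-|\tr B|^2/N\right).
\end{equation}
The inequalities of Kosaki \cite{Ko} and of Powers \& St{\o}rmer \cite{PS} state
that
\begin{equation}\label{kps}
\big\|\,|Y|-|Y'|\,\big\|_1^2\le2\|Y+Y'\|_1\|Y-Y'\|_1,\qquad
\|A^{1/2}-A'^{1/2}\|_2^2\le\|A-A'\|_1
\end{equation}
for Hermitian $Y,Y'$ and positive semidefinite $A,A'$.

\begin{Lemma}\label{flow}
Every traceless Hermitian $X$ with $\|X\|\le1$ can be written as
$X=\sum_{j=1}^2(L_j-U_jL_jU_j^*)$ with $L_j$ Hermitian and $\|L_j\|\le2^{10}$.
\end{Lemma}
\Proof
These sums form a compact convex set. By the separation theorem it suffices to
show, for Hermitian $Y$ and $Y_j=U_j^*YU_j$, that
$$\tr XY\le2^{10}\sum_j\|Y-Y_j\|_1 .$$
Neither side changes when we subtract a scalar from $Y$. After subtracting a
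median eigenvalue, the positive and negative parts $Y_\pm=\frac12(|Y|\pm Y)$ both
have rank at most $N/2$. We may assume $\|Y\|_1=1$, so that $\tr XY\le1$.
Put $\eta=\max_j\|Y-Y_j\|_1\le2$. We need $\eta\ge2^{-10}$.

Let $A$ be one of $Y_\pm$ with $\tr A\ge\frac12$. The first inequality of
(\ref{kps}) gives $\|A-U_j^*AU_j\|_1\le\sqrt\eta+\frac12\eta\le2\sqrt\eta$.
The matrix $B=A^{1/2}$ has $\|B\|_2^2\ge\frac12$, and its rank gives
$(\tr B)^2\le\frac12N\|B\|_2^2$. By (\ref{gap}) and the second inequality of
(\ref{kps}) we find $\frac18\le4\sqrt\eta$, as required.
\qed

\medskip
The last lemma is a form of Naimark's dilation theorem.

\begin{Lemma}\label{naimark}
Let $E^1,\dots,E^c$ be positive semidefinite operators on $R$ with sum $I$, and
let $\dim T\ge(c-1)\dim R$. Then $R\oplus T$ is an orthogonal direct sum of
subspaces $V_i\subseteq\im E^i\oplus T$ $(1\le i\le c)$.
\end{Lemma}
\Proof
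Extend the isometry $u\mapsto((E^i)^{1/2}u)_i$ from $R$ into $R^c$ to a unitary
map $R\oplus T'\to R^c$, where $T'\subseteq T$. Let $V_i$ be the preimage of the
$i$-th summand. Its projection to $R$ is $\im E^i$. Add the orthogonal complement
of $T'$ in $T$ to $V_1$.
\qed

\subsection{Proofs}

Put $c_1=3m^2+1$ and $\kappa=2^{15}/\alpha$.

\begin{Proposition}\label{signed}
There are colors $W^1,\dots,W^{c_1}$ on a space $G$, and Hermitian operators
$X_x^i$ living on $W_x^i$, such that $\sum_iX_x^i=I$ and $\|X_x^i\|\le\kappa$
for all $x$.
\end{Proposition}
\Proof
Put $U_0=I$. For $j=0,1,2$ consider on $\Cc^N\oplus\Cc^N$ the reflection
$$D_j=\begin{pmatrix}0&U_j^*\\U_j&0\end{pmatrix},$$
with spectral projections $D_j^\pm=\frac12(I\pm D_j)$.
It anticommutes with every matrix of the form $\diag(L,-U_jLU_j^*)$.
On $G=(\Cc^N\oplus\Cc^N)\ot\Cc^N$ we take the $c_1$ colors
$$
\diag(\Pi_x,\Pi_x)\ot I\qquad\mbox{and}\qquad
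W_x^{jab}=D_j^+\ot Z_x^a+D_j^-\ot Z_x^b ,
$$
where $0\le j\le2$ and $1\le a,b\le m$, and the $Z^a$ come from
Lemma \ref{frame}. The $W^{jab}$ are colors because $D_j$ does not depend on $x$.

Fix $x$ and apply Lemma \ref{flow} to $X=\alpha I-\Pi_x$.
Put $L_0=\frac12X-L_1-L_2$ and $A_j=2\diag(L_j,-U_jL_jU_j^*)$. Then
$$A_0+A_1+A_2=\diag(X,X),\qquad\|A_j\|\le2^{13}.$$
Since $A_j$ anticommutes with $D_j$, it equals
$D_j^+A_jD_j^-+D_j^-A_jD_j^+$. Put
$$F^{jab}=D_j^+A_jD_j^-\ot\lambda^2Z_x^aS_x^{-2}Z_x^b .$$
The Hermitian operator $F^{jab}+(F^{jab})^*$ lives on $W_x^{jab}$ and has norm
$\|F^{jab}\|\le2^{15}$. We have
$\lambda^2\sum_{a,b}Z_x^aS_x^{-2}Z_x^b=S_xS_x^{-2}S_x=I$, so for fixed $j$ these
operators add up to $A_j\ot I$. Therefore
$$\alpha I=\diag(\Pi_x,\Pi_x)\ot I+\sum_{j,a,b}\left(F^{jab}+(F^{jab})^*\right).$$
Divide by $\alpha$.
\qed

\begin{Proposition}\label{weak}
Let $\tau=\lceil\log_2(\kappa c_1)\rceil$. Then $\Gamma$ has a weak coloring with
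$c_2=2c_1+m\tau$ colors.
\end{Proposition}
\Proof
The space is $G\ot G\ot(\Cc^N)^{\ot\tau}$. The colors are the $W^i$ in either
factor $G$, and the $Z^a$ in any of the $\tau$ factors $\Cc^N$.
Fix $x$ and drop it from the notation. Put
$$
B=\frac1{c_1}\sum_iW^i,\qquad
M=\tfrac12(I-B)\ot I+\tfrac12I\ot(I-B),\qquad R=(I-S)^{\ot\tau}.
$$
Then $0\le B\le I$, so $M\ge0$. Also $\|R\|\le2^{-\tau}\le1/(\kappa c_1)$.
We have
\begin{equation}\label{split}
I=M\ot(I-R)+\tfrac12(B\ot I+I\ot B)\ot I+M\ot R .
\end{equation}
The telescoping identity
$$I-R=\sum_{t=1}^\tau\sum_{a=1}^m
(I-S)^{\ot(t-1)}\ot\lambda Z^a\ot I^{\ot(\tau-t)}$$
writes the first term of (\ref{split}) as a sum of positive semidefinite
operators, one living on each of the last $m\tau$ colors.
Since $\sum_iX^i=I$, the other two terms together equal the sum over $i$ of
$$
\frac1{2c_1}\,W^i\ot I\ot I+\frac12\,X^i\ot(I-B)\ot R
$$
and of the same operator with the two factors $G$ interchanged.
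The displayed operator lives on $W^i\ot I\ot I$. It is positive semidefinite,
because its second summand has norm at most $1/(2c_1)$.
\qed

\begin{Proposition}\label{dilate}
Suppose that $\Gamma$ has a weak $c$-coloring, and that
$c(1-\alpha)^\ell\le\alpha^2$. Then $\chi_Q(\Gamma)\le2c+\ell$.
\end{Proposition}
\Proof
Let the weak coloring consist of colors $Y^i$ and operators $E_x^i$ on $H$.
On $(\Cc^N)^{\ot\ell}$ define
$$
O_x^0=(I-\Pi_x)^{\ot\ell},\qquad
O_x^t=(I-\Pi_x)^{\ot(t-1)}\ot\Pi_x\ot I^{\ot(\ell-t)}\quad(1\le t\le\ell).
$$
These are projections with sum $I$, and $O^1,\dots,O^\ell$ are colors.
Let $e_0,e_1$ be the coordinate projections of $\Cc^2$. On the space
${\cal H}=(\Cc^N)^{\ot\ell}\ot\Cc^N\ot H\ot\Cc^2$ we take the $\ell$ colors
$O_x^t\ot I\ot I\ot I$ with $t\ge1$, and the $2c$ colors
$$
Y_x^{si}=I\ot I\ot Y_x^i\ot e_s+I\ot\Pi_x\ot I\ot e_{1-s}
\qquad(s=0,1,\ 1\le i\le c).
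$$
It suffices to split ${\cal H}$, for each $x$, into mutually orthogonal subspaces,
one inside the image of each of these projections. Put
$$
R_s=\im(O_x^0\ot I\ot I\ot e_s),\qquad
T_s=\im(O_x^1\ot\Pi_x\ot I\ot e_{1-s}).
$$
These four spaces are mutually orthogonal, and
$\dim R_s/\dim T_s=(1-\alpha)^\ell/\alpha^2\le1/c$.
Note that $T_s\subseteq\im Y_x^{si}$ for every $i$.
So Lemma \ref{naimark}, applied to the operators $O_x^0\ot I\ot E_x^i\ot e_s$ on
$R_s$, splits $R_s\oplus T_s$ into subspaces of the spaces $\im Y_x^{si}$.
What remains of ${\cal H}$ is the orthogonal sum of the images of
$O_x^1\ot(I-\Pi_x)\ot I\ot I$ and of $O_x^t\ot I\ot I\ot I$ for $2\le t\le\ell$.
These receive the first $\ell$ colors.
\qed

\Proofof{Theorem \ref{main}}
Apply Proposition \ref{dilate} with $c=c_2$ and
$\ell=\lceil\alpha^{-1}\ln(c_2/\alpha^2)\rceil$.
From $\alpha\le\frac12$ we get $m\le501/\alpha$, $\tau\le20/\alpha$ and
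$\ell\le10/\alpha^2$. Hence
$$\chi_Q(\Gamma)\le12m^2+4+2m\tau+\ell\le4\cdot10^6/\alpha^2 .$$
Now let $1/\alpha$ tend to $\xi_f(\Gamma)$.
\qed

\section{The Kneser case}

\Proofof{Corollary \ref{kneser}}
The images of the coclique under the automorphism group cover all vertices
equally often. So $\chi_f\le h$, and Theorem \ref{main} applies.
The graph $K(n,d)$ has valency $\binom{n-d}{d}$ and smallest eigenvalue
$-\binom{n-d-1}{d-1}$, so $h=n/d$. The $d$-sets through a fixed point form a
coclique of the required size.
\qed

\medskip
The lower bound uses an operator-valued version of the winding number of a
3-coloring (cf.\ Youngs \cite{Yo}). The commutation in the first step is due to
Ji \cite{Ji}.

\Proofof{Proposition \ref{four}}
Suppose that $(P_x^a)$ is a quantum 3-coloring, and let $x\sim y$.
For $a\ne a'$ we have $P_x^aP_y^bP_x^{a'}=0$. This is clear for $b\in\{a,a'\}$,
and follows for the third value of $b$ since the sum over $b$ vanishes.
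So the projections at $x$ commute with those at $y$.

Put $u_x=\sum_ae^{2\pi ia/3}P_x^a$. For $x\sim y$ the unitary $u_x^*u_y$ has only
the eigenvalues $e^{\pm2\pi i/3}$. Hence $u_x^*u_y=\exp(2\pi i\,s_{xy}/3)$ for a
reflection $s_{xy}=-s_{yx}$. Put $g_{xy}(t)=\exp(its_{xy})$.
For $x\sim y\sim z$ we have
$$
g_{xy}(t)g_{yz}(t)=\cos^2t\;I+i\cos t\sin t\,(s_{xy}+s_{yz})
-\sin^2t\;s_{xy}s_{yz}.
$$
At $t=2\pi/3$ this equals $u_x^*u_z$, and at $t=-2\pi/3$ it equals $u_xu_z^*$.
These two values determine both $s_{xy}+s_{yz}$ and $s_{xy}s_{yz}$.
So for every $t$ the product depends on $x$ and $z$ only.

The neighborhood complex has as simplices the sets of vertices with a common
neighbor. We have attached a matrix to each directed edge $(x,z)$ of this
complex. The product around a 2-simplex is $I$, as one sees by using the same $y$
for all three sides. For $K(n,d)$ the complex is $(n-2d-1)$-connected \cite{Lo},
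hence simply connected. Therefore the product of the $g_{xy}(t)$ along any closed
walk of even length in $K(n,d)$ is $I$.

Let $g(t)$ be the product along an odd cycle. Then $g(t)^2=I$, so $\tr g(t)$ is an
integer, and by continuity it is constant. But $g(0)=I$ and $g(\pi)=-I$.
\qed

\section{Borsuk graphs}

\subsection{Five families of reflections}

Fix $k$ and put $N=2^{k+3}$. Choose pairwise anticommuting reflections
$\gamma_0,\dots,\gamma_k$ of $\Cc^N$. For $x\in S^k$ the matrix
$\gamma(x)=\sum x_i\gamma_i$ is a traceless reflection, and
$\|\gamma(x)-\gamma(y)\|=|x-y|$.

\begin{Lemma}\label{generic}
There are unitaries $U_1,\dots,U_5$ such that for each $x\in S^k$ no nonzero
matrix anticommutes with three of the reflections $D_a(x)=U_a\gamma(x)U_a^*$.
\end{Lemma}
\Proof
If there is such a matrix $Y$, then there is a Hermitian one. Its spectrum is
symmetric about 0, so it has $p\ge2$ distinct eigenvalues. Let their
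multiplicities be $m_1,\dots,m_p$, and put
$\sigma=N^2-\sum m_i^2=\sum m_i(N-m_i)\ge p(N-1)$.
The Hermitian matrices with these multiplicities form a set of real dimension
$\sigma+p$.

A traceless reflection that anticommutes with $Y$ interchanges the eigenspaces of
each pair of opposite nonzero eigenvalues, and acts as a traceless reflection on
the kernel. These reflections form a set of dimension $\frac12\sum m_i^2$.
This is codimension $\frac12\sigma$ in the manifold of all traceless reflections,
and $U\mapsto U\gamma(x)U^*$ is a fibration over that manifold.
So the semialgebraic set of all bad tuples $(x,Y,U_a,U_b,U_c)$ with these
multiplicities has dimension at most
$$k+\sigma+p+3N^2-\tfrac32\sigma\le3N^2+k-\tfrac12p(N-3)<3N^2 .$$
Hence the bad triples $(U_a,U_b,U_c)$ have Haar measure zero.
\qed

\medskip
Put $D_a^\pm(x)=\frac12(I\pm D_a(x))$. The map
$X\mapsto\sum_\pm D_a^\pm(x)XD_a^\pm(x)$ is a projection of the space of
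matrices, and its kernel consists of the matrices that anticommute with $D_a(x)$.
So for each triple $A\subset\{1,\dots,5\}$ the sum $\Phi_{x,A}$ of the three maps
with $a\in A$ is invertible. By compactness there is a $\kappa\ge1$ such that
\begin{equation}\label{cb}
\|(\Phi_{x,A}^{-1}\ot{\rm id})(X)\|\le\tfrac1{36}\kappa\|X\|
\end{equation}
for all $x$, $A$ and $M$, and all operators $X$ on $\Cc^N\ot\Cc^M$.
(Tensoring a map on $N\times N$ matrices with an identity map increases its norm
by a factor at most $N^2$.) Put $\delta=1/(400\kappa)$.
Below, the index $i$ runs over the ten pairs $(a,\pm)$.

\begin{Lemma}\label{robust}
Let $x\in S^k$, let $R_1,\dots,R_5$ be mutually orthogonal projections on
$\Cc^M$, and put $Y^{a,\pm}=D_a^\pm(x)\ot(I-R_a)$. Let $Z^i$ be projections with
$\|Z^i-Y^i\|\le\delta$. Then there are positive semidefinite operators living on
the $Z^i$ with sum $I$.
\end{Lemma}
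\Proof
Put $R_0=I-\sum_{a}R_a$. Split a Hermitian $X$ into the 36 blocks
$(I\ot R_b)X(I\ot R_{b'})$. Apply (\ref{cb}) to each block, with a triple $A$ that
avoids $b$ and $b'$. Adding the results and taking Hermitian parts, we find
Hermitian $X^i$ with $X=\sum Y^iX^iY^i$ and $\|X^i\|\le\kappa\|X\|$.
Replacing each $Y^i$ by $Z^i$ changes this sum by at most
$20\delta\kappa\|X\|\le\frac12\|X\|$. By iteration, every Hermitian $X$ can be
written as $\sum Z^iX^iZ^i$ with $X^i$ Hermitian and $\|X^i\|\le2\kappa\|X\|$.

The operators
$$F^{a,\pm}=D_a^\pm(x)\ot\Big(\tfrac15R_0+\tfrac14\sum_{b\ne0,a}R_b\Big)$$
have sum $I$ and satisfy $\frac15Y^i\le F^i\le Y^i$.
Apply the previous paragraph to $X=I-\sum Z^iF^iZ^i$, which has norm at most
$20\delta$. The operators $Z^i(F^i+X^i)Z^i$ then have sum $I$, and each is at
least $(\frac15(1-\delta)-40\kappa\delta)Z^i\ge0$.
\qed

\subsection{Eleven colors}

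\Proofof{Theorem \ref{eleven}}
We first construct a weak 10-coloring on $H=\Cc^N\ot\Cc^M$, where $M$ is a large
prime. Choose five mutually unbiased orthonormal bases $(e_{aj})_{j\le M}$ of
$\Cc^M$, so that vectors from different bases have inner products of absolute
value $M^{-1/2}$.

For each pair $(a,j)$ choose a finite $\frac12\delta$-dense set
$V_{aj}\subset S^k$. Choose one more set $V\subset S^k$, of size $19k$.
We take all these vectors distinct, with any $k+1$ of them linearly independent.
By compactness there is an $\eps>0$ such that each $x\in S^k$ has
$|\langle x,w\rangle|\le2\eps$ for at most $k$ of the chosen vectors $w$.

The hyperplanes $w^\perp$ with $w\in V_{aj}$ cut $S^k$ into open cells.
These have diameter at most $\delta$: two points $x,x'$ at a larger distance are
separated by a $w$ close to $(x-x')/|x-x'|$. Pick a point in each cell, with
opposite points in opposite cells, and let $r_{aj}(x)$ be the point picked in the
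cell of $x$. Let $J(x)$ be the set of pairs $(a,j)$ such that
$|\langle x,w\rangle|\le\eps$ for some $w\in V_{aj}$. Then $|J(x)|\le k$. Define
$$
Z_x^{a,\pm}=\sum_{j\,:\,(a,j)\notin J(x)}D_a^\pm(r_{aj}(x))\ot e_{aj}e_{aj}^* .
$$
If $x\sim y$ and $(a,j)\notin J(x)\cup J(y)$, then $x$ and $-y$ lie in the same
cell, so $r_{aj}(y)=-r_{aj}(x)$. Since $D_a^\pm(r)D_a^\pm(-r)=0$, the $Z^{a,\pm}$
are colors.

Fix $x$. The at most $k$ vectors $e_{aj}$ with $(a,j)\in J(x)$ are within
$O_k(M^{-1/2})$ of an orthonormal system. So for large $M$ there are mutually
orthogonal projections $R_a$, each within $\frac12\delta$ of
$\sum_{j:(a,j)\in J(x)}e_{aj}e_{aj}^*$. We also have
$\|D_a^\pm(r_{aj}(x))-D_a^\pm(x)\|\le\frac12\delta$.
Thus Lemma \ref{robust} applies, and gives the weak 10-coloring.

Now take the direct sum of copies $H_w$ of $H$, one for each $w\in V\cup(-V)$.
Call $H_w$ {\em low} for $x$ if $\langle x,w\rangle<-\eps$, {\em high} if
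$\langle x,w\rangle>2\eps$, and {\em critical} otherwise.
If $x\sim y$, then no summand is low for both, and a summand that is high for one
is low for the other. So we get eleven colors as follows.
The last is the projection onto the low summands. Each of the other ten is $I$ on
the high summands, $Z_x^i$ on the critical ones, and 0 on the low ones.

Each $x$ has at most $2k$ critical summands and at least $18k$ high summands.
Apply Lemma \ref{naimark} with $c=10$, where $R$ is the sum of the critical
summands and $T$ the sum of the high ones. This splits $R\oplus T$ among the first
ten colors, and the low summands receive the eleventh.
\qed

\section{The Johnson and Hamming cases}

For earlier rank arguments of a related kind, see Bukh \& Cox \cite{BC} and
Golovnev \& Haviv \cite{GH}.

\Proofof{Theorem \ref{johnson}}
(i) The $d$-sets that contain a fixed $(s+1)$-set form a coclique.
So $\chi_f\le\binom n{s+1}/\binom d{s+1}$, and Theorem \ref{main} applies.

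(ii) We may assume $s\ge4$. Let $(\Pi_A)$ be a color on $\Cc^N$ in which all
projections have rank $\alpha N$. Let $\rho(t)$ be the average of
$\rk(\Pi_A\Pi_B)/N$ over the pairs with $|A\cap B|=t$.
Then $\rho(s)=0$ and $\rho(d)=\alpha$. Let $u$ be the power of 2 with
$\frac14\sqrt s<u\le\frac12\sqrt s$. We claim that
\begin{equation}\label{step}
\rho(t+\Delta)\le1/M+(M-1)\rho(t)
\end{equation}
for integers with $t\ge s$, $0\le\Delta\le\min(\frac12t,d-t)$ and $2\le M\le2u$.

Say that subsets $D_1,\dots,D_M$ of some ground set have {\em type}
$(\Delta,\lambda,\mu)$ if for $i\ne l$ one has $|D_i\setminus D_l|=\Delta$ and
$|D_i\cap D_l|=\lambda$, and exactly $\mu$ points lie outside $D_i\cup D_l$.
Complements of hyperplanes in the binary projective space with $4u-1$ points have
type $(u,u,u-1)$. The singletons of an $M$-set have type $(1,0,M-2)$.
Types add under disjoint union. Using $\lfloor\Delta/u\rfloor$ copies of the first
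family and fewer than $u$ of the second, we get a type $(\Delta,\lambda,\mu)$ with
$\lambda\le\Delta$ and $\mu\le\Delta+2u^2\le t$.

On new points take sets $A,B$ with $|A\cap B|=t-\lambda$ and
$|A\setminus B|=|B\setminus A|=d-t-\Delta$.
In all we have used $2d-t+\mu\le n$ points. The $d$-sets $A_i=A\cup D_i$ and
$B_l=B\cup D_l$ meet in $t+\Delta$ points if $i=l$, and in $t$ points otherwise.
The block matrix $(\Pi_{A_i}\Pi_{B_l})_{i,l}$ factors through $\Cc^N$, so
$$\sum_i\rk(\Pi_{A_i}\Pi_{B_i})\le N+\sum_{i\ne l}\rk(\Pi_{A_i}\Pi_{B_l}).$$
Averaging over all permutations of the $n$ points gives (\ref{step}).

Put $t_0=s$ and $t_{i+1}=\min(d,\lfloor\frac32t_i\rfloor)$, so that $t_\ell=d$.
We show that $\rho(t_i)\le\eta_i:=4s^{-2^{-i}}$ for $i\ge1$.
For $i=1$ take $M=2u$. In the induction step we may assume $\eta_i<1$.
Then $M=\lceil\eta_i^{-1/2}\rceil$ is allowed in (\ref{step}), and gives
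$\rho(t_{i+1})\le2\sqrt{\eta_i}=\eta_{i+1}$. Thus $\alpha\le\eta_\ell$.
\qed

\Proofof{Corollary \ref{hamming}}
For even $j$ the binary words of weight $\lfloor d/2\rfloor$ induce
$J(d,\lfloor d/2\rfloor,j/2)$ in $H(d,q,j)$. For this graph and for $J(2d,d,j)$
the number $s$ grows linearly with $d$, so $\ell$ is bounded.
Apply Theorem \ref{johnson}(ii) and $\xi_f\le\chi_Q$.
\qed

\end{document}
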